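\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theoi}{Theorem}
\renewcommand{\thetheoi}{\Alph{theoi}}
\newtheorem{theo}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem*{defin}{Definition}
\newtheorem*{remark}{Remark}

\newcounter{para}[subsection]
\renewcommand{\thepara}{\thesubsection.\arabic{para}}
\newcommand{\para}{\par\medskip\refstepcounter{para}\noindent{\bf\thepara.}\ }

\def\CC{{\mathbb C}}\def\ZZ{{\mathbb Z}}\def\RR{{\mathbb R}}\def\PP{{\mathbb P}}
\def\B{{\mathcal B}}\def\Li{{\mathcal L}}\def\Or{{\mathcal O}}\def\Gal{{\mathcal G}}
\def\lg{{\mathfrak g}}\def\lb{{\mathfrak b}}\def\ln{{\mathfrak n}}
\def\SL{{\rm SL}}\def\ul{\underline{\lambda}}\def\uw{\underline{w}}
\def\umu{\underline{\mu}}\def\unu{\underline{\nu}}

\title{The optimal saturation factor for polygons of flags\\ and for Richardson varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

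\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simple group. We study the invariants of a tensor product that do not vanish on the polygons of flags whose consecutive relative positions are bounded in the Bruhat order. In every type, the least saturation factor of this problem is the least common multiple of the coefficients of the highest root. The same integer is the least saturation factor for the characters of Richardson varieties.
\end{abstract}

\section{Introduction}

Let $G$ be a simple, simply connected complex group with Weyl group $W$, weight lattice $P$ and root lattice $Q$. For a tuple $\ul=(\lambda_1,\dots,\lambda_s)$ of dominant weights, put $V(\ul)=V(\lambda_1)\otimes\cdots\otimes V(\lambda_s)$. The tuples such that $V(n\ul)^G\neq0$ for some $n\geq1$ are cut out by inequalities indexed by Belkale--Kumar structure constants \cite{BK06,Re10}. Ressayre \cite{Re08} proved a product formula for these constants and for their quiver analogues, extending results of Richmond and of Derksen--Weyman. The inequalities say nothing about the size of $n$. Bounding it is the saturation problem.

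Let $m_1,\dots,m_r$ be the coefficients of the highest root, and let $k_G$ be their least common multiple:
$$
\begin{array}{c|ccccccc}
G&A_r&B_r,C_r,D_r&G_2&F_4&E_6&E_7&E_8\\\hline
k_G&1&2&6&12&6&12&60
\end{array}
$$
Assume that $\sum\lambda_i\in Q$ and $s=3$. One can take $n=1$ in type $A$, by Knutson--Tao \cite{KT} (see also \cite{DW}), and $n=k_G^2$ in general, by Kapovich--Millson \cite{KM08}. One can take $n=2$ in types $B$, $C$ and $G_2$ \cite{BK10,Sam,HS,KM06}. Kapovich and Millson conjecture that $n=1$ works in all simply laced types \cite{KM06}. The recent preprint \cite{OAI} proves this in type $D$.

Two refinements of the problem involve Schubert varieties. Kushwaha, Raghavan and Viswanath \cite{KRV} consider the Kostant--Kumar submodules of a tensor product. They prove saturation in type $A$ under a pattern avoidance condition. Besson, Jeralds and Kiers \cite{BJK} prove that Demazure characters are saturated outside type $E$. Here we solve a problem which contains all of these.

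\medskip
Let $\B=G/B$. For $x\in\B$, let $\ell_\lambda(x)\subset V(\lambda)$ be the line fixed by the stabilizer of $x$. Let $O_w\subset\B^2$ be the $G$-orbit of $(B,wB)$. For $\uw\in W^s$, set
$$
X(\uw)=\{x\in\B^s\,:\,(x_i,x_{i+1})\in\overline{O_{w_i}}\ \text{ for all }i\in\ZZ/s\ZZ\}.
$$
We call \emph{polygon variety} an irreducible component $Y$ of some $X(\uw)$ which satisfies one of the following conditions:
\begin{enumerate}
\item[(a)] some $w_i$ is the longest element $w_0$ (then $X(\uw)$ is irreducible);
\item[(b)] $Y$ contains a point which is stable for some ample line bundle on $\B^s$.
\end{enumerate}
Let $V(\ul)_Y$ be the $G$-submodule of $V(\ul)$ spanned by the lines $\bigotimes_i\ell_{\lambda_i}(x_i)$ for $x\in Y$. If all the $w_i$ equal $w_0$, it is the whole tensor product. For $\uw=(w,w_0,w_0)$, its invariants give the multiplicities in a Kostant--Kumar module.

\begin{theoi}\label{thi:poly}
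Let $Y$ be a polygon variety and assume that $\sum\lambda_i\in Q$. If $V(n\ul)_Y^G\neq0$ for some $n\geq1$, then $V(d\ul)_Y^G\neq 0$ for some divisor $d$ of one of the $m_j$. In particular $d\leq6$, and $V(k_G\ul)_Y^G\neq0$.
\end{theoi}

So no stretching is needed for $\SL_n$, whatever the relative positions. For the ordinary tensor product, the factor $k_G^2$ is replaced by $k_G$. Theorem~\ref{th:poly} below identifies $d$ as the order of the character by which the stabilizer of one semistable point acts on the line bundle.

\medskip
For $u\leq v$ in $W$, consider the Richardson variety $R_u^v=\overline{BvB/B}\cap\overline{B^-uB/B}$. Let $V(\lambda)_u^v$ be the span of the lines $\ell_\lambda(x)$ for $x\in R_u^v$. Let $\Pi_u^v(\lambda)$ be the convex hull of the weights $w\lambda$ with $u\leq w\leq v$.

\begin{theoi}\label{thi:rich}
For a positive integer $k$, the following are equivalent:
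\begin{enumerate}
\item $k_G$ divides $k$;
\item for any polygon variety $Y\subset\B^3$ and any $\ul$ with $\sum\lambda_i\in Q$, if $V(n\ul)_Y^G\neq0$ for some $n\geq1$ then $V(k\ul)_Y^G\neq0$;
\item for any $u\leq v$, any dominant $\lambda$ and any $\gamma\in(\lambda+Q)\cap\Pi_u^v(\lambda)$, the weight $k\gamma$ occurs in $V(k\lambda)_u^v$.
\end{enumerate}
\end{theoi}

We do not prove the Kapovich--Millson conjecture in type $E$. Theorem~\ref{thi:rich} shows that its extension to polygon varieties is false in types $D$ and $E$. A proof of the conjecture must therefore use the fact that the relative positions are unconstrained.

\medskip
Section~\ref{sec:gen} treats a general action of $G$. It shows that, at certain special points, the Cartier operator extracts $p$-th roots of invariant sections. This is an equivariant form of the Frobenius splitting criterion of Mehta--Ramanathan \cite{MR,BrKu}, and it parallels the extension of sections from log canonical centers \cite{Am}. Section~\ref{sec:poly} finds such a point in every polygon variety. These points play the part of the largest lifts of \cite{KT}. Section~\ref{sec:rich} proves Theorem~\ref{thi:rich}.

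\section{Invariant sections at a vertex}\label{sec:gen}

\subsection{Definitions}

Let $X$ be a smooth irreducible projective $G$-variety. Let $U\subset X$ be a non-empty $G$-stable open subset on which all the stabilizers are finite.

\begin{defin}
A \emph{logarithmic model} of $U$ consists of a smooth irreducible $G$-variety $Z$, a proper birational $G$-morphism $\pi:Z\to U$, a $G$-stable simple normal crossing divisor $E\subset Z$, and a $G$-invariant nowhere vanishing section $\Omega$ of $\omega_Z(E)$.

A \emph{stratum} is a connected component of an intersection of components of $E$; the variety $Z$ is itself a stratum. A \emph{vertex} is a point of $Z$ whose $G$-orbit is a stratum.
\end{defin}

Let $\Li$ be a $G$-linearized line bundle on $X$, not necessarily ample. A point is \emph{semistable} for $\Li$ if some invariant section of a positive power of $\Li$ does not vanish there.

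\subsection{Saturation at a vertex}

\begin{theo}\label{th:ppal}
Let $z$ be a vertex of a logarithmic model of $U$, and set $x=\pi(z)$. Let $n_1$ and $n_2$ be coprime positive integers. Assume that there exist $f_i\in H^0(X,\Li^{n_i})^G$ with $f_i(x)\neq0$, for $i=1,2$.
\begin{enumerate}
\item There exists $g\in H^0(U,\Li)^G$ with $g(x)\neq0$.
\item Assume moreover that $U$ has a projective good quotient and that all its points are semistable for $\Li$. Then $g$ extends to $X$.
\end{enumerate}
\end{theo}

\subsection{Proof of Theorem~\ref{th:ppal}}

\para
Set $\delta=\dim X-\dim G$ and fix a basis $(\xi_j)$ of $\lg$. The vector fields $\xi_j$ on $Z$ are tangent to $E$ and everywhere linearly independent. Contracting $\Omega$ with all of them gives a nowhere vanishing section $\omega$ of the vector bundle $\Omega^\delta_Z(\log E)$. It is $G$-invariant, because $G$ has no non-trivial character.

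Let $q:X\dashrightarrow X_0$ be a rational quotient, with $X_0$ smooth and $\CC(X_0)=\CC(X)^G$. By Rosenlicht's theorem, $\dim X_0=\delta$. Exactly $\delta$ components of $E$ pass through $z$; let $u_1,\dots,u_\delta$ be local equations for them. Choose a smooth locally closed subvariety $S\subset Z$ of dimension $\delta$ which meets $Gz$ transversally at $z$. The $u_i$ are local coordinates on $S$ at $z$.

\begin{lemma}\label{lem:omega}
There is a rational $\delta$-form $\omega_0$ on $X_0$ with $\omega=q^*\omega_0$. Moreover,
$$
\omega_{|S}=c\,\frac{du_1}{u_1}\wedge\cdots\wedge\frac{du_\delta}{u_\delta}\qquad\text{with }c(z)\neq0.
$$
\end{lemma}

\begin{proof}
Let $t_1,\dots,t_\delta$ be a transcendence basis of $\CC(X)^G$. Both $\omega$ and $dt_1\wedge\cdots\wedge dt_\delta$ are killed by contraction with each $\xi_j$. So they are proportional, and their ratio is invariant.

Let $(v_l)$ be local equations of $S$ which complete $(u_i)$ into a coordinate system. Up to a unit, $\Omega$ is $\bigwedge du_i/u_i\wedge\bigwedge dv_l$, and $c$ is $\det(\xi_j\cdot v_l)$. This determinant is non-zero at $z$ by transversality.
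\end{proof}

\para\label{par:cartier}
On a smooth variety over a perfect field of characteristic $p$, the Cartier operator $C$ sends closed rational forms to rational forms of the same degree. We use the following standard properties (see \cite[\S7]{Ka} and \cite[\S1.3]{BrKu}).
\begin{enumerate}
\item[(C1)] It commutes with pullback, and $C(h^p\eta)=h\,C(\eta)$.
\item[(C2)] It preserves regularity. It also preserves the property of having logarithmic poles along a simple normal crossing divisor.
\item[(C3)] In top degree and in local coordinates,
$$
C\Big(\sum_\alpha a_\alpha u^\alpha\bigwedge_i\frac{du_i}{u_i}\Big)=\sum_\alpha a_{p\alpha}^{1/p}\,u^\alpha\bigwedge_i\frac{du_i}{u_i}.
$$
\end{enumerate}

\para
We prove the first assertion. Let $D$ be the sum of the prime divisors of $X$ which are disjoint from $U$. Choose $m$ such that the order of $\omega$ along each of them lies in $[-m,m]$. Consider the finite dimensional $G$-module
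$$
M=H^0\big(X,\Li((m+1)D)\big).
$$
Suppose that every invariant element of $M$ vanishes at $x$. Then the evaluation at $x$ can be written as
\begin{equation}\label{eq:ev}
{\rm ev}_x=\sum_j\theta_j\circ\xi_j\qquad\text{with }\theta_j\in M^*.
\end{equation}
Choose integers $a_1,a_2$ with $a_1n_1+a_2n_2=1$. Then $e=f_1^{a_1}f_2^{a_2}$ is an invariant rational section of $\Li$, and $\varphi=f_1^{n_2}/f_2^{n_1}$ belongs to $\CC(X_0)$.

These finitely many data are defined over a finitely generated subring $A$ of $\CC$. After localizing $A$, we may assume that their properties persist modulo every maximal ideal. This applies to smoothness, irreducibility, the properness and birationality of $\pi$, the normal crossings, the non-vanishing of $\omega$, $c(z)$ and $f_i(x)$, the description of $D$ and the orders of $\omega$ along it. We may also assume that the formation of $M$ commutes with reduction, so that \eqref{eq:ev} persists. All but finitely many primes are residue characteristics of $A$. We reduce modulo a maximal ideal of residue characteristic $p>\max(m,n_1n_2)$.

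Write $p=b_1n_1+b_2n_2$ with $b_1,b_2\geq0$. Then $f=f_1^{b_1}f_2^{b_2}$ is a regular section of $\Li^p$ on $X$, and $f(x)\neq0$. Moreover $f=e^p\varphi^l$ for some $l\in\ZZ$. The form $\varphi^l\omega_0$ has top degree on $X_0$, so it is closed. Define a rational function $\psi$ on $X_0$ and a rational section $g$ of $\Li$ by
$$
C(\varphi^l\omega_0)=\psi\,\omega_0,\qquad g=e\cdot q^*\psi .
$$
The section $g$ is killed by all the $\xi_j$. If $e_0$ is a local generator of $\Li$, the form $(f/e_0^p)\,\omega=(e/e_0)^p\,q^*(\varphi^l\omega_0)$ is closed, and (C1) gives
\begin{equation}\label{eq:C}
C\big((f/e_0^p)\,\omega\big)=(g/e_0)\,\omega .
\end{equation}

By (C2), the right side of \eqref{eq:C} is a section of $\Omega_Z^\delta(\log E)$. As $\omega$ vanishes nowhere, $g$ is regular on $Z$, hence on $U$. Now let $t$ be a local equation of a component of $D$. The form $t^p(f/e_0^p)\,\omega$ is regular at the generic point of this component, so $t\,(g/e_0)\,\omega$ is regular there too. Hence $g$ has a pole of order at most $m+1$ along this component. We have shown that $g\in M$, and \eqref{eq:ev} forces $g(x)=0$.

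On the other hand, restrict \eqref{eq:C} to $S$ and compare the constant terms using (C3). We get
$$
\big((g/e_0)(x)\,c(z)\big)^p=(f/e_0^p)(x)\,c(z)\neq0 .
$$
This contradiction proves the first assertion.

\para
We return to $\CC$ for the second assertion. For some $n$, finitely many invariant sections $h_0,\dots,h_b$ of $\Li^n$ on $X$ have no common zero on $U$. They define a morphism $h:U/\!\!/G\to\PP^b$. Since $U/\!\!/G$ is projective, the ring
$$
\bigoplus_{j\geq0}H^0(U,\Li^{nj})^G=\bigoplus_{j\geq0}H^0\big(\PP^b,h_*\Or\otimes\Or(j)\big)
$$
is a finite module over $\CC[h_0,\dots,h_b]$. So $g^n$ satisfies a homogeneous monic equation whose coefficients are regular on $X$. As $X$ is normal, $g$ is regular on $X$.\qed

\section{Application to polygons of flags}\label{sec:poly}

\subsection{Semistable tuples of flags}

\para
Fix a maximal torus $T\subset B$, and let $\Phi$ be the root system. For $\chi\in P$, let $\Li_\chi$ be the usual line bundle on $\B$; thus $H^0(\B,\Li_\lambda)=V(\lambda)^*$ for $\lambda$ dominant. From now on, $X=\B^s$ and $\Li_{\ul}=\Li_{\lambda_1}\boxtimes\cdots\boxtimes\Li_{\lambda_s}$. By complete reducibility, $V(\ul)_Y^G\neq0$ if and only if some invariant section of $\Li_{\ul}$ is not identically zero on $Y$.

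The bundle $\Li_{\ul}$ is the pullback of an ample bundle on a product $X_{\ul}=\prod G/P_i$ of partial flag varieties, and the two bundles have the same sections. The Hilbert--Mumford criterion \cite{MFK} takes the following form (see \cite{BK06}). Let $\mathcal F$ be the finite set of the non-zero linear forms
$$
\ul\longmapsto\pm\sum_i\langle u_i\lambda_i,\varpi_j^\vee\rangle,
$$
where $u_i\in W$ and $\varpi_j^\vee$ is a fundamental coweight. Each $x\in X$ determines a subset $\mathcal F_x\subset\mathcal F$ such that $x$ is semistable for $\ul$ exactly when the forms of $\mathcal F_x$ are non-negative on $\ul$. When all the $\lambda_i$ are regular, $x$ is stable exactly when these forms are positive on $\ul$.

\begin{lemma}\label{lem:perturb}
Let $Y\subset X$ be irreducible. Assume that $Y$ contains a semistable point for $\ul$ and a stable point for a regular tuple $\umu$. Then there is a regular tuple $\unu$ such that $U=X^{ss}(\unu)$ consists of stable points, meets $Y$, and is contained in $X^{ss}(\ul)$.
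\end{lemma}

\begin{proof}
By openness, some $y\in Y$ has both properties. Let $\unu$ be an integral multiple of $\ul+\varepsilon\umu'$, where $\umu'$ is a general rational tuple close to $\umu$ and $\varepsilon>0$ is small and rational. No form of $\mathcal F$ vanishes on $\unu$. Those of $\mathcal F_y$ are positive on $\unu$. Those which are negative on $\ul$ are negative on $\unu$.
\end{proof}

\para
Let $x\in X^{ss}(\ul)$. The closure of the orbit of its image in $X_{\ul}^{ss}$ contains a unique closed orbit $G\bar x$. The stabilizer of $\bar x$ acts on the fiber of the line bundle by a character of finite order. We denote this order by $d(x,\ul)$.

\begin{lemma}\label{lem:gcd}
The integers $n\geq1$ such that some invariant section of $\Li_{\ul}^n$ is non-zero at $x$ have greatest common divisor $d=d(x,\ul)$. Moreover, $d$ is already the greatest common divisor of two of them.
\end{lemma}

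\begin{proof}
An invariant section is non-zero at $x$ if and only if it is non-zero at $\bar x$. Its degree is then a multiple of $d$. Let $f$ be such a section, of degree $n$. The orbit $G\bar x$ is closed in the affine open set $\{f\neq0\}$ of $X_{\ul}$, and it carries a non-zero invariant section of degree $d$. Since $G$ is reductive, this section extends to an invariant section on $\{f\neq0\}$. Multiplying by a large power $f^j$, we get an invariant section on $X_{\ul}$ of degree $d+jn$ which is non-zero at $\bar x$.
\end{proof}

Let $\alpha_1,\dots,\alpha_r$ be the simple roots, let $\alpha_0$ be the lowest root, and set $m_0=1$.

\begin{lemma}\label{lem:order}
If $\sum\lambda_i\in Q$, then $d(x,\ul)$ divides one of the $m_j$.
\end{lemma}

\begin{proof}
Some semisimple element $t$ of the stabilizer of $\bar x$ acts on the fiber by a root of unity of order $d=d(x,\ul)$. We may assume that $t\in T$. Let $H$ be the connected centralizer of $t$, and let $Q_H$ be its root lattice. The center $Z(H)$ contains $t$ and has character group $P/Q_H$.

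Every fixed point of $t$ in $G/P_i$ is $H$-conjugate to a $T$-fixed point. Hence $Z(H)$ fixes $\bar x$, and it acts on the dual of the fiber by a weight $\gamma=\sum u_i\lambda_i$ with $u_i\in W$. Note that $\gamma\in Q$. This character of $Z(H)$ has finite order, divisible by $d$. So $d$ divides the order of the torsion subgroup of $Q/Q_H$.

Up to $W$, a proper subset $\{\alpha_j:j\in J\}$ of $\{\alpha_0,\dots,\alpha_r\}$ is a base of the root system of $H$ (see \cite{So}). Then $Q/Q_H$ is generated by the $\alpha_j$ for $j\notin J$, with the single relation $\sum_{j\notin J}m_j\alpha_j=0$. Its torsion subgroup is cyclic of order $\gcd_{j\notin J}m_j$.
\end{proof}

\subsection{Closed galleries}

In this subsection, $U=X^{ss}(\unu)$ is non-empty and consists of stable points, for a regular tuple $\unu$. We build a logarithmic model of $U$. It is a cyclic analogue of the brick manifolds of \cite{Es}.

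\para
Let $N=\ell(w_0)$ and $n=sN$. Let $(s_1,\dots,s_n)$ be the concatenation of $s$ reduced words for $w_0$. The variety of galleries
$$
\Gal=\{(z_0,\dots,z_n)\in\B^{n+1}\,:\,(z_{a-1},z_a)\in\overline{O_{s_a}}\ \text{ for }1\leq a\leq n\}
$$
is an iterated $\PP^1$-bundle over $\B$. The divisors $E_a=\{z_{a-1}=z_a\}$ have simple normal crossings. Writing $\Li_\chi(z_a)$ for the pullback of $\Li_\chi$ by the projection $z_a$, we have
\begin{equation}\label{eq:can}
\omega_\Gal\Big(\sum_aE_a\Big)\simeq\Li_{-\rho}(z_0)\otimes\Li_{-\rho}(z_n).
\end{equation}
Indeed, the relative canonical bundle of the $a$-th $\PP^1$-bundle is $\Or(-E_a)\otimes\Li_\rho(z_{a-1})\otimes\Li_{-\rho}(z_a)$, as one sees by restricting to a fiber and to the section $E_a$. The isomorphism \eqref{eq:can} is equivariant, because $\Gal$ is projective and $G$ has no non-trivial character.

Set $\pi(z)=(z_0,z_N,\dots,z_{(s-1)N})$, and
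$$
Z=\{z\in\Gal\,:\,z_n=z_0\ \text{ and }\ \pi(z)\in U\},\qquad E=Z\cap\bigcup_aE_a .
$$

\para\label{par:bend}
Fix $z\in Z$. For $0\leq a<n$, let $B_a$ be the stabilizer of $z_a$, with Lie algebra $\lb_a$ and nilradical $\ln_a$. Since $z$ has a finite stabilizer, $\bigcap\lb_a=0$. The orthogonal of $\sum\lb_a$ for the Killing form is $\bigcap\ln_a$. Therefore
\begin{equation}\label{eq:sum}
\sum_a\lb_a=\lg .
\end{equation}
Any $b=(b_0,\dots,b_{n-1})\in\prod B_a$ \emph{bends} $z$ into the gallery $z^b$ defined by
$$
z^b_0=z_0,\qquad z_a^b=b_0\cdots b_{a-1}z_a .
$$
The pair $(z^b_{a-1},z^b_a)$ is the translate of $(z_{a-1},z_a)$ by $b_0\cdots b_{a-1}$. In particular, $z^b$ and $z$ lie on the same divisors $E_a$.

\begin{lemma}\label{lem:model}
The pair $(Z,E)$ and the map $\pi$ form a logarithmic model of $U$.
\end{lemma}

\begin{proof}
Bending fixes $z_0$ and, by \eqref{eq:sum}, moves $z_n$ in every direction. So the map $(z_0,z_n)$ to $\B^2$ is transverse to the diagonal at $z$, even after restriction to the intersection of the $E_a$ containing $z$. Hence $Z$ is smooth and $E$ is a simple normal crossing divisor. The normal bundle of $Z$ in $\Gal$ is the pullback of the tangent bundle of $\B$, whose determinant is $\Li_{2\rho}$. Adjunction and \eqref{eq:can} show that $\omega_Z(E)$ is equivariantly trivial.

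The map $\pi:Z\to U$ is proper. It sends the dense open subset $Z-E$ isomorphically onto the set of the $x\in U$ whose consecutive flags are opposite. So $Z$ is irreducible and $\pi$ is birational.
\end{proof}

\begin{lemma}\label{lem:vertex}
Every stratum of $(Z,E)$ contains a vertex.
\end{lemma}

\begin{proof}
We must show that a minimal stratum $\Sigma$ is one orbit. The map $\Sigma\to U$ is proper and $U/G$ is projective. So $H^0(\Sigma,\Or)^G$ is a finite dimensional domain; that is, the invariant regular functions on $\Sigma$ are constant.

By minimality, each $E_a$ either contains $\Sigma$ or is disjoint from it. Accordingly, set $\sigma_a=1$ or $\sigma_a=s_a$. Then $(z_{a-1},z_a)\in O_{\sigma_a}$ on $\Sigma$. On the homogeneous space $O_{\sigma_a}$, the bundles $\Li_\chi(z_{a-1})$ and $\Li_{\sigma_a\chi}(z_a)$ are equivariantly isomorphic. Composing such isomorphisms, we obtain
$$
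\tau:\Li_\chi(z_0)\longrightarrow\Li_{w\chi}(z_n),\qquad\text{where } w=\sigma_n\cdots\sigma_1 .
$$

We claim that $w$ fixes no non-zero weight. Assume that $w\chi=\chi$. Then $\tau$ is the multiplication by an invariant function on $\Sigma$, hence by a non-zero constant. Fix $z\in\Sigma$. Let $\psi_a$ be the character by which $B_a$ acts on the fiber of $\Li_{\sigma_a\cdots\sigma_1\chi}$ at $z_a$. By \eqref{eq:sum}, the subvariety $\{b_0\cdots b_{n-1}=1\}$ of $\prod B_a$ is smooth at the identity, with tangent space $\{\sum\xi_a=0\}$. For $b$ in this subvariety and close to the identity, $z^b$ belongs to $\Sigma$. The equivariance of each factor of $\tau$ gives
$$
\tau(z^b)=\tau(z)\prod_a\psi_a(b_a)^{-1}.
$$
So $\sum d\psi_a(\xi_a)=0$ whenever $\xi_a\in\lb_a$ and $\sum\xi_a=0$. This means that the $d\psi_a$ are the restrictions of one linear form on $\lg$. Let $\eta\in\lg$ represent it for the Killing form. Since $\eta$ is orthogonal to each $\ln_a$, it lies in $\bigcap\lb_a=0$. Hence $d\psi_0=0$ and $\chi=0$. The claim is proved.

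It follows that $(1-w)P$ has finite index in $P$. So every $\Li_\chi(z_a)$ has a positive power which is equivariantly trivial on $\Sigma$. In particular, for $j$ sufficiently divisible, the invariant sections of $\Li_{\unu}^j$ are all proportional on $\Sigma$. These sections separate the orbits of $U$, so $\pi(\Sigma)$ is one orbit. The fibers of $\pi_{|\Sigma}$ are complete, and the ample bundle $\bigotimes_a\Li_\rho(z_a)$ is torsion on them. So they are finite, and $\dim\Sigma=\dim G$. Since $\Sigma$ is irreducible and all its orbits have this dimension, it is one orbit.
\end{proof}

\subsection{A saturation theorem for polygon varieties}

\begin{theo}\label{th:poly}
Let $Y$ be a polygon variety such that $V(n\ul)_Y^G\neq0$ for some $n\geq1$. Then there exists $x\in Y\cap X^{ss}(\ul)$ such that, for every $n\geq1$, the following are equivalent:
\begin{enumerate}
\item some invariant section of $\Li_{\ul}^n$ on $X$ is non-zero at $x$;
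\item $d(x,\ul)$ divides $n$.
\end{enumerate}
\end{theo}

\begin{proof}
We first reduce case (a) of the definition to case (b). Choose maximal tori of a compact form of $G$ with finite intersection, and list all the flags fixed by each of them. Give these flags the weight $\rho$. The resulting tuple is a zero of the moment map and has a finite stabilizer, so it is stable. Let $h$ be its length. If $w_i=w_0$, insert $h$ new flags between $x_i$ and $x_{i+1}$ and label all the new sides by $w_0$. This replaces $Y$ by $Y\times\B^h$. The latter contains a stable point for the weights $\rho$ on the old flags and $j\rho$ on the new ones, when $j$ is large. Extending $\ul$ by zeros changes neither the invariant sections nor the integers $d(x,\ul)$.

We may thus choose $U$ by Lemma~\ref{lem:perturb}, and consider the logarithmic model of Lemma~\ref{lem:model}. In the $i$-th block of $(s_1,\dots,s_n)$, select a reduced subword for $w_i$. Intersect $Z$ with the divisors $E_a$ for all the letters which are not selected. The map $\pi$ sends this intersection onto $X(\uw)\cap U$. Since $\pi$ is proper, the irreducible component $Y\cap U$ is the image of one stratum. By Lemma~\ref{lem:vertex}, this stratum contains a vertex $z$.

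Set $x=\pi(z)$ and $d=d(x,\ul)$. By Lemma~\ref{lem:gcd}, the first assertion implies the second one, and Theorem~\ref{th:ppal} applies to $\Li=\Li_{\ul}^d$. It gives an invariant section of $\Li_{\ul}^d$ on $X$ which is non-zero at $x$. The powers of this section prove the converse.
\end{proof}

Theorem~\ref{thi:poly} follows from Theorem~\ref{th:poly} and Lemma~\ref{lem:order}.

\begin{remark}
If the line bundle descends to $X_{\ul}^{ss}/\!\!/G$, then $d(x,\ul)=1$ for all $x$. In that case no stretching is needed, for any $G$ and any polygon variety.
\end{remark}

\section{Application to Richardson varieties}\label{sec:rich}

\subsection{An interpretation of the weights}

Recall that $R_u^v$ is irreducible of dimension $\ell(v)-\ell(u)$, and that its $T$-fixed points are the $wB$ with $u\leq w\leq v$ \cite{Ri}. Consider the polygon variety $Y=X(v,u^{-1}w_0,w_0)$ in $\B^3$.

\begin{lemma}\label{lem:weights}
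Let $\lambda$ be dominant and let $\gamma\in P$. For $j$ such that $j\rho-\gamma$ is dominant, set $\ul_j=(j\rho-\gamma,\lambda,j\rho)$.
\begin{enumerate}
\item If $V(\ul_j)_Y^G\neq0$ for some $j$, then $\gamma$ is a weight of $V(\lambda)_u^v$.
\item If $\gamma$ is a weight of $V(\lambda)_u^v$, then $V(\ul_j)_Y^G\neq0$ for all large $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
The open subset $X^\circ\subset\B^3$ where $x_1$ and $x_3$ are opposite is isomorphic to $G\times_T\B$. It meets $Y$ in the dense subset $G\times_TR_u^v$. The invariant sections of $\Li_{\ul_j}$ on $X^\circ$ correspond to the linear forms on the weight space $V(\lambda)_\gamma$. Such a section is non-zero on $Y$ if and only if the linear form is non-zero on $V(\lambda)_u^v$. The first assertion follows.

The complement of $X^\circ$ is the zero set of an invariant section of $\Li_{(\rho,0,\rho)}$. Multiplication by a large power of this section makes any section on $X^\circ$ regular on $\B^3$. This proves the second assertion.
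\end{proof}

\begin{lemma}\label{lem:polytope}
If $\gamma\in P\cap\Pi_u^v(\lambda)$, then $n\gamma$ is a weight of $V(n\lambda)_u^v$ for some $n\geq1$.
\end{lemma}

\begin{proof}
Write $n\gamma=\sum n_w\,w\lambda$, where $u\leq w\leq v$ and the $n_w$ are non-negative integers with sum $n$. The coordinate $p_w$ on the extremal weight space $V(\lambda)_{w\lambda}$ is non-zero on $R_u^v$. By irreducibility, so is $\prod p_w^{n_w}$.
\end{proof}

\subsection{Richardson varieties fixed by a finite group}

\para
Let $\Psi\subset\Phi$ be a closed subsystem, with root lattice $Q_\Psi$. Let $H\supset T$ be the connected reductive subgroup with roots $\Psi$, and let $W_H$ be its Weyl group. For $w\in W$, set
$$
\ell'(w)=\#\{\alpha\in\Phi^+-\Psi\,:\,w^{-1}\alpha<0\}.
$$
The orbit $HwB/B$ is a copy of the flag variety of $H$. In it, the $(B\cap H)$-orbit of $wB$ has dimension $\ell(w)-\ell'(w)$.

\begin{lemma}\label{lem:sub}
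Assume that $uB$ lies in the closure of $(B\cap H)vB/B$ and that $\ell'(u)=\ell'(v)$. Then $R_u^v$ is the Richardson variety of $H$ defined by $uB$ and $vB$ in $HvB/B$. Moreover, every weight of $V(\lambda)_u^v$ lies in $u\lambda+Q_\Psi$.
\end{lemma}

\begin{proof}
This Richardson variety of $H$ is contained in $R_u^v$ and has dimension $\ell(v)-\ell(u)$. So the two varieties coincide. Hence $Z(H)$ acts trivially on the connected variety $R_u^v$, and it acts by the character $u\lambda$ on every line $\ell_\lambda(x)$ with $x\in R_u^v$.
\end{proof}

\begin{lemma}\label{lem:examples}
Let $m\geq2$ be a coefficient of the highest root. There exist $\Psi$, $u$ and $v$ as in Lemma~\ref{lem:sub} such that
\begin{enumerate}
\item the group $(Q\cap\RR\Psi)/Q_\Psi$ is cyclic of order $m$;
\item the affine span of $\Pi_u^v(\rho)$ is $u\rho+\RR\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume first that $m=2$. Then $\Phi$ is not of type $A$, so it has a standard Levi subsystem $\Phi_1$ of type $D_4$, $B_2$ or $G_2$. We choose $\Psi\subset\Phi_1$, and $u$ in the Weyl group of $\Phi_1$, as follows.
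\begin{itemize}
\item In type $D_4$, $\Psi=\{\pm e_1\pm e_2,\ \pm e_3\pm e_4\}$ and $u$ changes the signs of $e_2$ and $e_4$. The inversions of $u$ are $e_2\pm e_3$ and $e_2\pm e_4$.
\item In type $B_2$, $\Psi$ is the set of the long roots and $u$ is the reflection in the short simple root.
\item In type $G_2$, $u$ has length two. The four positive roots $\alpha$ with $u^{-1}\alpha>0$ are consecutive. The first and the last are orthogonal, and $\Psi$ consists of these two roots and their opposites.
\end{itemize}
Let $r_1$ be the rank of $\Phi_1$ and $N_1$ its number of positive roots. In each case, $\Psi$ has $r_1$ positive roots, which are pairwise orthogonal and span a sublattice of index two. They are kept positive by $u^{-1}$, and $\ell(u)=(N_1-r_1)/2$. The product $w_1$ of their reflections is the longest element for both $\Psi$ and $\Phi_1$. Set $v=w_1u$. Then $\ell(v)-\ell(u)=N_1-2\ell(u)=r_1$, so $\ell'(u)=\ell'(v)$. Thus $R_u^v$ is the whole flag variety $HuB/B$, and the second assertion holds.

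Assume now that $m\geq3$, so that $G$ is exceptional. In its extended Dynkin diagram, a chain starts from $\alpha_0$ with coefficients $1,2,\dots,\max_jm_j$. Let $\alpha_j$ be the node of this chain with coefficient $m$, and set $\eta=\varpi_j^\vee$. Let $\Psi$ be the set of the roots $\alpha$ such that $m$ divides $\langle\alpha,\eta\rangle$. It has base $\{\alpha_i:0\leq i\leq r,\ i\neq j\}$, so $Q/Q_\Psi\simeq\ZZ/m\ZZ$. In this base, $\alpha_0$ is an end of a component of type $A_{m-1}$.

Let $\Phi_L$ be the set of the roots orthogonal to $\eta$, and let $W_L\subset W_H$ be its Weyl group. The group $W_H$ acts on the $m$ elements of $W_H\eta$ as the full symmetric group, and $W_L$ is the stabilizer of $\eta$. So $W_L$ is transitive on $W_H\eta-\{\eta\}$. No root of $\Phi-\Psi$ is orthogonal to $\eta$. Hence, for $w\in W_H$,
$$
\ell'(w)=\#\{\alpha\in\Phi-\Psi\,:\,\langle\alpha,\eta\rangle>0>\langle\alpha,w\eta\rangle\}.
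$$
This number depends only on the $W_L$-orbit of $w\eta$. Therefore $\ell'$ is constant on $W_H-W_L$.

The positive system $\Psi\cap\Phi^+$ has exactly one simple root $\beta$ outside $\Phi_L$. Let $u=s_\beta$, and let $v$ be the longest element of $W_H$. Lemma~\ref{lem:sub} applies, and the interval $[u,v]$ is $W_H-W_L$. It contains $W_Lu$ and $uW_L$. So the direction of the affine span of $\Pi_u^v(\rho)$ contains $\Phi_L$ and $s_\beta\Phi_L$. Since $m\geq3$, the root $\beta$ is not orthogonal to $\Phi_L$. Hence this direction also contains $\beta$, and it equals $\RR\Psi$.
\end{proof}

\subsection{Proof of Theorem~\ref{thi:rich}}

The first assertion implies the second one, by Theorem~\ref{th:poly} and Lemma~\ref{lem:order}.

Assume the second assertion, and let $\gamma\in(\lambda+Q)\cap\Pi_u^v(\lambda)$. By Lemmas~\ref{lem:polytope} and~\ref{lem:weights}, there exist $n$ and $j$ such that $V(n\ul_j)_Y^G\neq0$. The sum of the three weights of $\ul_j$ is $2j\rho+\lambda-\gamma$, which lies in $Q$. So $V(k\ul_j)_Y^G\neq0$. By Lemma~\ref{lem:weights}, $k\gamma$ is a weight of $V(k\lambda)_u^v$.

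Finally, assume the third assertion. Let $m\geq2$ be a coefficient of the highest root, and take $\Psi$, $u$ and $v$ as in Lemma~\ref{lem:examples}. Let $\lambda$ be a large multiple of $\rho$. The polytope $\Pi_u^v(\lambda)$ then contains a large ball of $u\lambda+\RR\Psi$. So it contains a point $\gamma$ such that $\gamma-u\lambda$ lies in $Q$ and has order $m$ modulo $Q_\Psi$. By assumption, $k\gamma$ is a weight of $V(k\lambda)_u^v$. Lemma~\ref{lem:sub} gives $k(\gamma-u\lambda)\in Q_\Psi$, so $m$ divides $k$. Hence $k_G$ divides $k$.\qed

\begin{remark}
In this last example, $k\gamma$ can occur in $V(k\lambda)_u^v$ only if $m$ divides $k$. Taking $m=\max_jm_j$, we see that the bound $d\leq\max_jm_j$ given by Theorem~\ref{thi:poly} is attained in every type.
\end{remark}

\end{document}
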